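\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ener}{\mathcal{E}}
\newcommand{\Tree}{\mathcal{T}}
\newcommand{\indc}{\mathbf{1}}
\DeclareMathOperator*{\osc}{osc}

\title{The strong Liouville property for unimodular random graphs of cubic growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every positive harmonic function on a unimodular random graph~$(G,o)$ is almost surely constant if
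\begin{equation*}
\liminf_{r\to\infty}r^{-3}\,\E|B(o,r)|<\infty\,.
\end{equation*}
This condition is sharp: the conclusion can fail, with bounded degrees, if~$r^3$ is multiplied by any function tending to infinity. In particular, the strong Liouville theorem for groups of polynomial growth does not extend to unimodular random graphs. The proof requires no Poincar\'e or isoperimetric inequality, and it allows a conformal change of the graph metric. As an application, we obtain a three-dimensional counterpart of the recurrence theorem of Benjamini and Schramm: distributional limits of finite sphere packings in~$\R^3$ with bounded degrees carry no nonconstant positive harmonic functions. This statement is false in~$\R^4$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and overview}

Let~$G$ be a connected, locally finite simple graph. We consider positive solutions of
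\begin{equation*}
\Delta h(x)\coloneqq\sum_{y\sim x}\bigl(h(y)-h(x)\bigr)=0\qquad(x\in G)\,.
\end{equation*}
The graph has the \emph{strong Liouville property} if all of them are constant. When simple random walk is transient, this says that its Martin boundary is a single point. We ask which bounds on the volume of balls imply this property when~$G$ is a unimodular random graph.

\paragraph{Arbitrary graphs and groups.} The answer is classical if there is either no homogeneity or exact homogeneity. A graph with bounded degrees and quadratic growth is recurrent, so it has the strong Liouville property. The exponent two cannot be increased: there are transient graphs of growth~$r^{2+\eps}$, and attaching a ray to any transient graph produces a nonconstant positive harmonic function. For Cayley graphs, polynomial growth of any order suffices. This is due to Margulis~\cite{Margulis} for nilpotent groups, and it follows in general from the Harnack inequality of Hebisch and Saloff-Coste~\cite{HSC}.

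\paragraph{Unimodular random graphs.} These graphs are homogeneous in law, in the sense of the mass transport principle~\cite{AL}. They include Cayley graphs, clusters of invariant percolation on Cayley graphs, and distributional limits of finite graphs. Several Liouville theorems for groups extend to them. Benjamini and Curien~\cite{BC.stationary} showed that subexponential growth excludes nonconstant bounded harmonic functions. Polynomial growth excludes nonconstant sublinear ones, by the work of Benjamini, Duminil-Copin, Kozma and Yadin~\cite{BDKY} and of Ganguly, Lee and Peres~\cite{GLP}.

These proofs use the entropy of the walk and require a bound on the growth of the function. For positive harmonic functions, the available results on transient random graphs rest on a Harnack inequality, which unimodularity and a volume bound do not provide. To our knowledge, it was not known for any exponent greater than two whether polynomial growth of that order implies the strong Liouville property. We show that the critical exponent is three, and that the property holds at this exponent (Theorems~\ref{t.volume} and~\ref{t.sharpness}).

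\paragraph{Sphere packings.} Benjamini and Schramm~\cite{BS} proved that distributional limits of finite planar graphs with bounded degrees are recurrent. By the circle packing theorem, this is a statement about tangency graphs of discs in~$\R^2$. For balls in~$\R^3$ recurrence fails, as~$\Z^3$ shows. We prove that the strong Liouville property still holds in dimension three, and that it does not hold in dimension four (Theorems~\ref{t.packing} and~\ref{t.sharpness}).

\subsection{Main results}

A random rooted graph~$(G,o)$, possibly with marks on its vertices and edges, is \emph{unimodular} if
\begin{equation}
\E\sum_{x\in G}F(G,o,x)=\E\sum_{x\in G}F(G,x,o)
\label{e.mtp}
\end{equation}
for every nonnegative Borel function~$F$ of isomorphism classes of doubly rooted marked graphs. We call~$F(G,x,y)$ the mass sent from~$x$ to~$y$. We write~$B(x,r)$ for the closed ball in the graph distance.

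\begin{theoremA}[Cubic volume growth]
\label{t.volume}
Let~$(G,o)$ be a unimodular random graph such that
\begin{equation}
\liminf_{r\to\infty}r^{-3}\,\E|B(o,r)|<\infty\,.
\label{e.cubic}
\end{equation}
Then, almost surely, every positive harmonic function on~$G$ is constant.
\end{theoremA}

The degrees need not be bounded, and nothing is assumed about the growth of the harmonic function.

\paragraph{Conformal growth.} The volume may be measured in other metrics. A \emph{normalized length} is a random assignment of numbers~$\ell(e)\in[0,\infty)$ to the edges, possibly using additional randomness, such that~$(G,\ell,o)$ is unimodular and
\begin{equation}
\E\bigl[\rho(o)^2\bigr]\leq1\,,\qquad\mbox{where}\qquad\rho(x)\coloneqq\Bigl(\sum_{e\ni x}\ell(e)^2\Bigr)^{1/2}\,.
\label{e.normalized}
\end{equation}
Let~$d_\ell$ be the resulting path pseudometric, with closed balls~$B_\ell(x,R)$. Normalized lengths are an edge version of the conformal metrics of Lee~\cite{Lee.growth}. On a transient graph,~$g(x,y)$ denotes the symmetric Green function.

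\begin{theoremA}[Cubic conformal growth]
\label{t.conformal}
Let~$(G,o)$ be a unimodular random graph. Suppose that there are normalized lengths~$\ell_n$ and numbers~$R_n\to\infty$ such that the random variables~$R_n^{-3}|B_{\ell_n}(o,R_n)|$ are tight. Then, almost surely, every positive harmonic function on~$G$ is constant. Almost surely on the event that~$G$ is transient,
\begin{equation}
\lim_{y\to\infty}\frac{g(x,y)}{g(o,y)}=1\qquad\mbox{for every }x\in G\,.
\label{e.ratio}
\end{equation}
\end{theoremA}

Theorem~\ref{t.volume} corresponds to constant lengths. The limit~\eqref{e.ratio} also gives the existence of the harmonic measure from infinity. Indeed, if~$S$ is finite and~$H(y,a)$ is the probability that the walk from~$y$ first enters~$S$ at~$a$, then~$g(y,z)=\sum_{a\in S}H(y,a)g(a,z)$ for~$z\in S$. The matrix~$(g(a,z))_{a,z\in S}$ is positive definite, so~$H(y,\cdot)/g(o,y)$ converges to the equilibrium measure of~$S$.

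\paragraph{Limits of packings.} A \emph{packing} in~$\R^d$ is a family of closed balls with disjoint interiors. In its tangency graph, two balls are adjacent if they touch. We call~$(G,o)$ a \emph{limit of packings in~$\R^d$} if it is the limit in law, for the local topology, of~$(G_n,o_n)$, where~$G_n$ is the tangency graph of a finite, possibly random, packing and~$o_n$ is a uniformly chosen vertex. If~$G_n$ is disconnected, we keep the component of~$o_n$. Every such limit is unimodular.

\begin{theoremA}[Sphere packings in three dimensions]
\label{t.packing}
Let~$(G,o)$ be a limit of packings in~$\R^3$ with~$\E[\deg(o)^3]<\infty$. Then the conclusions of Theorem~\ref{t.conformal} hold.
\end{theoremA}

The radii of touching balls need not be comparable, and~$G$ may have exponential growth. For finite packings, the theorem gives a Harnack inequality at most vertices, with a constant close to one.

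\begin{corollaryA}[A Harnack inequality at most vertices]
\label{c.finite}
For every~$\eps>0$ and~$D,m\geq1$ there is~$r\geq m$ with the following property. In the tangency graph of any finite packing in~$\R^3$ with degrees at most~$D$, all but a proportion~$\eps$ of the vertices~$x$ satisfy
\begin{equation}
\max_{B(x,m)}h\leq(1+\eps)\min_{B(x,m)}h
\label{e.finite}
\end{equation}
for every positive function~$h$ on~$B(x,r+1)$ which is harmonic in~$B(x,r)$.
\end{corollaryA}

\paragraph{Sharpness.} Neither the growth rate in Theorem~\ref{t.volume} nor the dimension in Theorem~\ref{t.packing} can be increased.

\begin{theoremA}[Sharpness of the growth rate and of the dimension]
\label{t.sharpness}
Each of the following classes contains a unimodular random graph of bounded degree which almost surely carries a nonconstant positive harmonic function.
\begin{enumerate}[label=\textup{(\roman*)}]
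\item\label{i.growth} For any given function~$\phi$ with~$\phi(r)\to\infty$ as~$r\to\infty$, the graphs which satisfy
\begin{equation*}
\sup_{x\in G}|B(x,r)|\leq\phi(r)\,r^3
\end{equation*}
along a deterministic sequence~$r\to\infty$, and~$\sup_x|B(x,r)|\leq Cr^3\log^5r$ for all~$r\geq2$.
\item\label{i.four} The limits of packings in~$\R^4$.
\end{enumerate}
\end{theoremA}

Part~\ref{i.growth} shows that~\eqref{e.cubic} is optimal among conditions imposed along a sequence of radii. For a bound imposed at every radius, it leaves a logarithmic gap. We do not know, for instance, whether~$\E|B(o,r)|\leq Cr^3\log r$ for all~$r\geq2$ is sufficient.

\subsection{Relation to previous work}

\paragraph{Harnack inequalities in random media.} Barlow~\cite{Barlow} proved the Harnack inequality on large balls, and hence the strong Liouville property, for supercritical Bernoulli percolation on~$\Z^d$. For ergodic conductances satisfying moment conditions, see Andres, Deuschel and Slowik~\cite{ADS} and Bella and Sch\"affner~\cite{Bella.Schaffner}. Boivin and Rau~\cite{BR} used estimates of this kind to construct the harmonic measure from infinity. These results hold in every dimension and depend on the Sobolev and Poincar\'e inequalities of the lattice or of the cluster. Our hypotheses give only an upper bound on the volume.

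\paragraph{Potential theory on limits of packings.} Benjamini and Curien~\cite{BC.packing} proved that limits of packings in~$\R^d$ are~$d$-parabolic, under a local uniformity condition on the radii. That result concerns the nonlinear~$d$-Laplacian. Lee constructed conformal metrics of growth~$R^d$ on limits of packings and bounded their spectral dimension~\cite{Lee.packing}. He also showed that quadratic conformal growth implies recurrence, under a condition on the degrees~\cite{Lee.growth}. Theorem~\ref{t.conformal} identifies a consequence of cubic conformal growth. The metric that we need for Theorem~\ref{t.packing} is that of~\cite{Lee.packing}; we include a short construction in Lemma~\ref{l.packing}.

\paragraph{Other ingredients.} Lemma~\ref{l.hardy} is a form of Moser's logarithmic estimate~\cite{Moser}, obtained by the usual construction of Hardy weights from the square root of a superharmonic function; see~\cite{KPP} for graphs. Our examples use subdivisions of the canopy tree of~\cite{AW}, joined to the rest of the graph only at the leaves. Such a tree is a conductor insulated along its length. Insulated conductors are also used in~\cite{AAKT} to violate the Harnack inequality for degenerate elliptic equations.

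\subsection{Ideas of the proof}

\paragraph{Counting poles.} Say that a pole~$y$ \emph{serves} a vertex~$x$ if~$g(\cdot,y)$ drops by a factor greater than~$1+\eps$ along an edge at~$x$. Suppose that the strong Liouville property fails. Then, for some~$\eps>0$, a positive fraction of the vertices are each served by all the poles on an infinite path. Within distance~$R$, such a vertex is served by at least~$cR$ poles.

In the other direction, the logarithmic estimate bounds the number of vertices served by one pole. If balls of radius~$R$ have volume~$V(R)$, then one pole serves at most~$CV(R)/R^2$ vertices within that distance. The mass transport principle equates the two counts on average, and so
\begin{equation*}
cR\leq C\,\frac{V(R)}{R^2}\,.
\end{equation*}
This is a contradiction if~$V(R)=o(R^3)$.

\paragraph{The critical exponent.} For~$V(R)\leq CR^3$ we must improve the first count by an arbitrarily large factor. We choose the path so that a ratio of Green functions is close to its upper limit at infinity. A positive harmonic function is then nearly zero on the path, and hence on balls of any fixed radius around it. All the poles in these balls serve~$x$.

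This gives many more poles, except where the graph is locally one-dimensional or has large degrees. In a transient unimodular graph such places are rare. We can therefore give their vertices a large weight while keeping the expected weight of the root small. Counting with these weights proves the theorem.

\paragraph{The examples.} A ray cannot be attached to every vertex of a graph without destroying unimodularity. A canopy tree can be attached to an infinite set of vertices, and it then acts as one ray shared by all of them. It carries a current from infinity and delivers one unit at each leaf. If the set of leaves has a finite Green potential, the resulting voltage is a nonconstant positive harmonic function.

\subsection{Organization}

Section~\ref{s.green} contains the deterministic estimates on Green functions. Section~\ref{s.transport} combines them to prove Theorems~\ref{t.volume} and~\ref{t.conformal}. Section~\ref{s.packing} treats packings in~$\R^3$, and Section~\ref{s.sharpness} constructs the examples.

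\subsection{Notation}

The graph distance is~$d$, and~$y\to\infty$ means that~$y$ leaves every finite set. A function~$f$ is superharmonic if~$\Delta f\leq0$, and its energy is the sum over unoriented edges
\begin{equation*}
\Ener(f)\coloneqq\sum_{xy}\bigl(f(x)-f(y)\bigr)^2\,.
\end{equation*}
If~$f$ is superharmonic at~$z$ and nonnegative on~$B(z,1)$, then
\begin{equation}
f(z')\leq\deg(z)f(z)\qquad(z'\sim z)\,.
\label{e.one.step}
\end{equation}
We write~$P$ for the transition operator of simple random walk. On a transient graph,~$g(x,y)\coloneqq\sum_{n\geq0}P^n(x,y)/\deg(y)$ is symmetric,~$-\Delta g(\cdot,y)=\indc_{\{y\}}$, and~$P^ng(\cdot,y)\to0$ pointwise. We use the Nash-Williams criterion and Thomson's principle as in~\cite[Chapter~2]{LP}. Constants~$c,C$ may change from line to line.

\section{Ratios of Green functions}
\label{s.green}

In this section~$G$ is a fixed transient graph. We reduce the Liouville property to a statement about ratios of Green functions, and then prove the two estimates which enter the counting argument. For neighbors~$x\sim x'$, let
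\begin{equation*}
\beta(x,x')\coloneqq\limsup_{y\to\infty}\frac{g(x,y)}{g(x',y)}\,.
\end{equation*}
By~\eqref{e.one.step}, this number is at most~$\deg(x')$.

\begin{lemma}[Reduction to Green functions]
\label{l.reduction}
Every positive harmonic function~$h$ satisfies~$h(x)\leq\beta(x,x')h(x')$ for all~$x\sim x'$.
\end{lemma}

\begin{proof}
For an integer~$r\geq1$, let~$h_r(z)$ be the expected value of~$h$ at the first visit to~$B(x,r)$ of the walk started at~$z$, counted as zero if there is no visit. Then~$h_r\leq h$, with equality on~$B(x,r)$, and~$h_r$ is harmonic outside this ball. Hence~$\mu\coloneqq-\Delta h_r$ is nonnegative and supported on~$\{y:d(x,y)=r\}$. The difference~$h_r-\sum_yg(\cdot,y)\mu(y)$ is harmonic, and its absolute value is bounded by a finite combination of Green functions. Applying~$P^n$ shows that it vanishes. Therefore
\begin{equation*}
\frac{h(x)}{h(x')}\leq\max_{d(x,y)=r}\frac{g(x,y)}{g(x',y)}\,,
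\end{equation*}
and we let~$r\to\infty$.
\end{proof}

Fix~$0<\eps\leq1$. The set of poles which serve~$x$ is
\begin{equation*}
A_x\coloneqq\bigl\{y\in G:g(x,y)>(1+\eps)g(x',y)\mbox{ for some }x'\sim x\bigr\}\,.
\end{equation*}
The next lemma limits the number of sets~$A_x$ that can contain a given pole.

\begin{lemma}[Logarithmic estimate]
\label{l.hardy}
For every~$y\in G$ and every finitely supported function~$\eta$,
\begin{equation}
\sum_{x:\,y\in A_x}\eta(x)^2\leq32\eps^{-2}\,\Ener(\eta)\,.
\label{e.hardy}
\end{equation}
\end{lemma}

\begin{proof}
Let~$f\coloneqq g(\cdot,y)^{1/2}$. For each edge~$xx'$, the inequality of arithmetic and geometric means gives
\begin{equation*}
\bigl(\eta(x)-\eta(x')\bigr)^2\geq\eta(x)^2\Bigl(1-\frac{f(x')}{f(x)}\Bigr)+\eta(x')^2\Bigl(1-\frac{f(x)}{f(x')}\Bigr)\,.
\end{equation*}
We sum over the edges and use~$1-t=\frac12(1-t^2)+\frac12(1-t)^2$. Since~$f^2$ is superharmonic, the terms of the first kind have a nonnegative sum at each vertex. Thus
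\begin{equation*}
\Ener(\eta)\geq\frac12\sum_x\eta(x)^2\sum_{x'\sim x}\Bigl(1-\frac{f(x')}{f(x)}\Bigr)^2\,.
\end{equation*}
If~$y\in A_x$, some neighbor satisfies~$1-f(x')/f(x)\geq1-(1+\eps)^{-1/2}\geq\eps/4$.
\end{proof}

Given integers~$m,D\geq1$, call a vertex~$y$ \emph{tame} if all degrees in~$B(y,m)$ are at most~$D$. A \emph{thick path for~$x$} is an infinite self-avoiding path in~$A_x$ such that~$B(y,m)\subseteq A_x$ for each of its tame vertices~$y$. It need not start at~$x$.

\begin{lemma}[Existence of thick paths]
\label{l.thick}
If~$\beta(x,x')\geq1+2\eps$ for some~$x'\sim x$, then for every~$m$ and~$D$ there is a thick path for~$x$.
\end{lemma}

\begin{proof}
Write~$\beta\coloneqq\beta(x,x')$ and choose~$\delta>0$ with~$2\delta D^{2m}<\eps$. We find a path on which the ratio of Green functions exceeds~$\beta-\delta$, and then extend a weaker bound to its neighborhood.

\smallskip
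\emph{Step 1.} The path. Let
\begin{equation*}
v\coloneqq g(x,\cdot)-(\beta-\delta)g(x',\cdot)\qquad\mbox{and}\qquad U\coloneqq\{v>0\}\,.
\end{equation*}
The set~$U$ is infinite by the definition of~$\beta$, and~$U\subseteq A_x$. Suppose that a connected component~$U'$ of~$U$ does not contain~$x$. Since~$v$ is subharmonic away from~$x$, the function~$v\indc_{U'}$ is subharmonic on~$G$. Hence
\begin{equation*}
v\indc_{U'}\leq P^n(v\indc_{U'})\leq P^ng(x,\cdot)\longrightarrow0\,,
\end{equation*}
which is impossible. Thus~$U$ is connected and infinite, and it contains an infinite self-avoiding path~$\gamma$.

\smallskip
\emph{Step 2.} Its neighborhood. The function~$f\coloneqq(\beta+\delta)g(x',\cdot)-g(x,\cdot)$ is positive and harmonic outside a finite set. After removing an initial segment, we may assume that~$\gamma$ stays at distance greater than~$m+1$ from this set. On~$\gamma$ we have~$f\leq2\delta g(x',\cdot)$. If~$y\in\gamma$ is tame and~$z\in B(y,m)$, then~\eqref{e.one.step}, applied along a geodesic first to~$f$ and then to~$g(x',\cdot)$, gives
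\begin{equation*}
f(z)\leq D^mf(y)\leq2\delta D^mg(x',y)\leq2\delta D^{2m}g(x',z)<\eps g(x',z)\,.
\end{equation*}
Therefore~$g(x,z)>(\beta-\eps)g(x',z)\geq(1+\eps)g(x',z)$, and~$z\in A_x$.
\end{proof}

\section{Mass transport and the Liouville theorem}
\label{s.transport}

We now prove Theorems~\ref{t.conformal} and~\ref{t.volume}. We first define the weights and show that the poles around a thick path have large total weight. We then compare this lower bound with Lemma~\ref{l.hardy} by mass transport.

\subsection{The weight of a thick path}

Let~$G$ be a transient graph with edge lengths~$\ell$, and define~$\rho$ as in~\eqref{e.normalized}. Fix~$T\geq1$, integers~$M,D\geq1$ and a radius~$R\geq40TM$. Tame vertices and thick paths are understood with~$m=5M$. Call~$y$ \emph{exceptional} if it is not tame or if
\begin{equation}
|B(y,M)\cap B_\ell(y,R)|<T^2M\,.
\label{e.thin}
\end{equation}
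The weight of a vertex is
\begin{equation}
w(y)\coloneqq\frac1T+T\,\indc_{\{y\text{ is exceptional}\}}+\rho(y)\indc_{\{\rho(y)>T\}}\,.
\label{e.weight}
\end{equation}
The constant in the following lower bound does not depend on~$T$.

\begin{lemma}[Weight of the poles serving a vertex]
\label{l.weight}
Suppose that~$B_\ell(x,R)$ is finite and that a thick path for~$x$ starts in~$B_\ell(x,R/2)$. Then
\begin{equation*}
W\coloneqq\sum_{y\in A_x\cap B_\ell(x,2R)}w(y)\geq\frac R{20}\,.
\end{equation*}
\end{lemma}

\begin{proof}
We shorten the path so that it passes through disjoint balls, and then bound its length by~$W$.

\smallskip
\emph{Step 1.} Shortening the path. Let~$\gamma$ be the thick path and~$y_0$ its first vertex. Define vertices~$y_i$ along~$\gamma$ as follows. If~$y_i$ is not tame, let~$y_{i+1}$ be the next vertex of~$\gamma$. If~$y_i$ is tame, let~$y_{i+1}$ be the vertex which follows the last visit of~$\gamma$ to~$B(y_i,4M)$, and join the two by a geodesic~$\gamma_i$ of~$G$. This geodesic has~$4M+1\leq5M$ edges, so it lies in~$A_x$. The balls~$B(y_i,2M)$ with~$y_i$ tame also lie in~$A_x$. They are pairwise disjoint, because~$d(y_i,y_j)>4M$ whenever~$y_i$ is tame and~$j>i$.

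These edges and geodesics form a path with infinitely many distinct vertices. Stop it at its first exit from~$B_\ell(x,R)$, and let~$\Pi$ be the set of vertices visited before the exit. Then~$\Pi\subseteq A_x\cap B_\ell(x,R)$. Erasing loops and bounding the length of each edge by the value of~$\rho$ at its initial vertex, we obtain
\begin{equation}
\frac R2\leq\sum_{y\in\Pi}\rho(y)\leq T|\Pi|+W\,.
\label{e.length}
\end{equation}

\smallskip
\emph{Step 2.} Counting its vertices. Let~$I$ be the number of geodesics~$\gamma_i$ completed before the exit. For each of them, we claim that
\begin{equation}
\sum_{y\in B(y_i,2M)\cap B_\ell(x,2R)}w(y)\geq TM\,.
\label{e.piece}
\end{equation}
The first~$M$ vertices of~$\gamma_i$ belong to~$\Pi\cap B(y_i,M)$. If they are all exceptional, each has weight at least~$T$. Otherwise one of them, say~$y$, violates~\eqref{e.thin}. The set~$B(y,M)\cap B_\ell(y,R)$ then contributes at least~$T^2M$ vertices to the sum, each of weight at least~$1/T$. This proves~\eqref{e.piece}, and disjointness gives~$TMI\leq W$.

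Apart from the vertices~$y_i$ which are not tame,~$\Pi$ has at most~$5M(I+1)$ elements. Each vertex of~$\Pi$ which is not tame contributes at least~$T$ to~$W$. Hence
\begin{equation*}
T|\Pi|\leq5TM(I+1)+W\leq5TM+6W\,.
\end{equation*}
Since~$5TM\leq R/8$, inserting this in~\eqref{e.length} gives~$7W\geq3R/8$, and so~$W\geq R/20$.
\end{proof}

\subsection{Proofs of Theorems~\ref{t.conformal} and~\ref{t.volume}}

The next lemma controls the lengths in a ball by the number of vertices in a larger ball.

\begin{lemma}[Lengths in a ball]
\label{l.lengths}
Let~$\ell$ be a normalized length, and let~$B'$ denote either~$B$ or~$B_\ell$. For~$r,J>0$,
\begin{equation}
\E\Bigl[\indc_{\{|B'(o,2r)|\leq J\}}\sum_{y\in B'(o,r)}\rho(y)^2\Bigr]\leq J\,.
\label{e.lengths}
\end{equation}
Consequently, for each fixed integer~$N\geq1$,
\begin{equation}
\lim_{R\to\infty}\ \sup_\ell\ \P\bigl[B(o,N)\not\subseteq B_\ell(o,R)\bigr]=0\,,
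\label{e.inclusion}
\end{equation}
where the supremum is over normalized lengths on~$(G,o)$.
\end{lemma}

\begin{proof}
By~\eqref{e.mtp}, the left side of~\eqref{e.lengths} is the expectation of~$\rho(o)^2$ times the number of~$x\in B'(o,r)$ with~$|B'(x,2r)|\leq J$. If there is such an~$x$, then~$B'(o,r)\subseteq B'(x,2r)$, so this number is at most~$J$. This proves~\eqref{e.lengths}.

If~$B(o,N)\not\subseteq B_\ell(o,R)$, then~$\rho>R/N$ somewhere in~$B(o,N)$. By~\eqref{e.lengths} and Markov's inequality, this has probability at most~$\P[|B(o,2N)|>J]+JN^2R^{-2}$. Let~$R\to\infty$ and then~$J\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.conformal}]
Positive harmonic functions on a recurrent graph are constant. We will show that, almost surely on the event of transience,
\begin{equation}
\beta(o,x')\leq1\qquad\mbox{for every }x'\sim o\,.
\label{e.goal}
\end{equation}
A property which holds almost surely at the root holds almost surely at every vertex, by~\eqref{e.mtp}. Applying~\eqref{e.goal} to both orientations of each edge then gives~\eqref{e.ratio}, and Lemma~\ref{l.reduction} gives the Liouville property.

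Suppose that~\eqref{e.goal} fails. Then there are~$0<\eps\leq1$ and~$b>0$ such that the event
\begin{equation*}
\Omega\coloneqq\bigl\{G\mbox{ is transient and }\beta(o,x')\geq1+2\eps\mbox{ for some }x'\sim o\bigr\}
\end{equation*}
has probability~$5b$. We work with~$\ell=\ell_n$ and~$R=R_n/10$, where~$n$ will be chosen last.

\smallskip
\emph{Step 1.} The volume bound and the choice of~$T$. By tightness, there is~$K_0\geq1$ such that~$\P[|B_\ell(o,10R)|>K_0R^3]\leq b$ for all~$n$. Set~$K\coloneqq K_0/b$. By~\eqref{e.lengths} and Markov's inequality, the conditions
\begin{equation}
|B_\ell(x,5R)|<\infty\qquad\mbox{and}\qquad\sum_{y\in B_\ell(x,5R)}\rho(y)^2\leq KR^3
\label{e.good.volume}
\end{equation}
hold at~$x=o$ with probability at least~$1-2b$. Fix
\begin{equation}
T\coloneqq\frac{2000K}{b\eps^2}\,.
\label{e.T}
\end{equation}

\smallskip
\emph{Step 2.} The expected weight. On a transient graph,~$|B(o,M)|/M\to\infty$ as~$M\to\infty$. Otherwise, infinitely many pairs of consecutive spheres about~$o$ would have a bounded number of vertices. The edges between them would form infinitely many disjoint cutsets of bounded size, and~$G$ would be recurrent by the Nash-Williams criterion. We can therefore choose~$M$, and then~$D$, so that
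\begin{equation*}
\P\bigl[G\mbox{ is transient},\ |B(o,M)|<T^2M\bigr]\leq\frac1{3T^2}\qquad\mbox{and}\qquad\P[o\mbox{ is not tame}]\leq\frac1{3T^2}\,.
\end{equation*}
These choices do not depend on~$n$. By~\eqref{e.inclusion}, for large~$n$ the probability that~$G$ is transient and~$o$ is exceptional is at most~$T^{-2}$. Also~$\E[\rho(o)\indc_{\{\rho(o)>T\}}]\leq1/T$ by~\eqref{e.normalized}. Thus the weight~\eqref{e.weight} satisfies
\begin{equation}
\E\bigl[w(o)\indc_{\{G\text{ is transient}\}}\bigr]\leq\frac3T\,.
\label{e.mean.weight}
\end{equation}

\smallskip
\emph{Step 3.} The mass sent. Call a vertex~$x$ of a transient graph \emph{good} if it satisfies~\eqref{e.good.volume} and a thick path for~$x$ starts in~$B_\ell(x,R/2)$. This is a Borel condition: the existence of the path means that the set of~$y\in A_x$ which are not tame or satisfy~$B(y,5M)\subseteq A_x$ has an infinite component meeting that ball.

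On~$\Omega$ there is a thick path for~$o$, by Lemma~\ref{l.thick}. Choose~$N$, independently of~$n$, so that with probability at least~$4b$ the event~$\Omega$ occurs and such a path starts in~$B(o,N)$. By~\eqref{e.inclusion} and Step~1, the root is good with probability at least~$b$ for large~$n$. Fix~$n$ so large that this holds, together with~\eqref{e.mean.weight} and~$R\geq40TM$.

Let every good vertex~$x$ send mass~$w(y)$ to each~$y\in A_x\cap B_\ell(x,2R)$. By Lemma~\ref{l.weight}, the expected mass sent by the root is at least~$bR/20$.

\smallskip
\emph{Step 4.} The mass received. Suppose that~$y$ receives mass from a vertex~$x_0$. Every vertex sending mass to~$y$ then lies in~$B_\ell(x_0,4R)$. The function
\begin{equation*}
\eta\coloneqq\min\bigl\{1,\bigl(5-d_\ell(x_0,\cdot)/R\bigr)_+\bigr\}
\end{equation*}
equals one on this ball and vanishes outside~$B_\ell(x_0,5R)$. It changes by at most~$\ell(e)/R$ along an edge~$e$. Since~$x_0$ satisfies~\eqref{e.good.volume}, the support of~$\eta$ is finite and
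\begin{equation*}
\Ener(\eta)\leq R^{-2}\sum_{z\in B_\ell(x_0,5R)}\rho(z)^2\leq KR\,.
\end{equation*}
By Lemma~\ref{l.hardy}, at most~$32\eps^{-2}KR$ vertices send mass to~$y$. Combining this with~\eqref{e.mtp},~\eqref{e.mean.weight} and Step~3, we obtain
\begin{equation*}
\frac{bR}{20}\leq\frac{96KR}{\eps^2T}\,.
\end{equation*}
This contradicts~\eqref{e.T} and proves~\eqref{e.goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.volume}]
Condition~\eqref{e.cubic} implies~$\E\deg(o)<\infty$. The constant length~$\ell\equiv(1+\E\deg(o))^{-1/2}$ is therefore normalized. Along a sequence of radii attaining the lower limit in~\eqref{e.cubic}, Markov's inequality gives the tightness required in Theorem~\ref{t.conformal}.
\end{proof}

\section{Sphere packings}
\label{s.packing}

To deduce Theorem~\ref{t.packing}, we need lengths of cubic growth on finite tangency graphs. Their existence is a result of Lee~\cite{Lee.packing}. We use the following form.

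\begin{lemma}[A metric on a finite packing]
\label{l.packing}
There is an absolute constant~$C_0$ with the following property. Let~$(S_v)_{v\in V}$ be a finite packing in~$\R^3$ and let~$k\geq2$ be an integer. There is~$\omega:V\to[0,2]$ such that
\begin{equation}
\sum_{v\in V}\omega(v)^3\leq\frac{1000|V|}k\,,
\label{e.packing.norm}
\end{equation}
and such that, from any vertex, at most~$C_0k$ vertices can be reached by paths of the tangency graph along which the sum of~$\omega$ is less than one.
\end{lemma}

\begin{proof}
Let~$z_v$ and~$s_v$ be the center and radius of~$S_v$. Choose closed Euclidean balls~$Q_1,Q_2,\ldots$ successively, taking for~$Q_j$ a ball of least radius which contains at least~$k$ centers outside~$Q_1\cup\cdots\cup Q_{j-1}$. Stop when fewer than~$k$ centers remain. This produces at most~$|V|/k$ balls. If~$Q_j$ has center~$c_j$ and radius~$r_j$, set
\begin{equation*}
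\eta_j(z)\coloneqq\min\bigl\{2,\bigl(3-|z-c_j|/r_j\bigr)_+\bigr\}\qquad\mbox{and}\qquad\omega(v)\coloneqq\max_j\,\osc_{S_v}\eta_j\,,
\end{equation*}
where an empty maximum is zero.

\smallskip
\emph{Step 1.} The bound~\eqref{e.packing.norm}. The oscillation of~$\eta_j$ on~$S_v$ is at most~$2\min\{1,s_v/r_j\}$, and it vanishes unless~$S_v$ meets the concentric ball~$3Q_j$. In that case~$S_v\cap5Q_j$ contains a ball of radius~$\min\{s_v,r_j\}$. Comparing volumes gives~$\sum_v(\osc_{S_v}\eta_j)^3\leq2^3\cdot5^3$. We sum over~$j$.

\smallskip
\emph{Step 2.} The vertices which can be reached. Suppose that~$v'$ can be reached from~$v$ as in the statement. Consecutive balls of the path touch, so~$|\eta_j(z_v)-\eta_j(z_{v'})|<1$ for every~$j$. Let~$j$ be the first index with~$\eta_j(z_v)\geq1$; it depends only on~$v$. Then~$\eta_j(z_{v'})>0$ and~$\eta_i(z_{v'})<2$ for~$i<j$, which gives
\begin{equation*}
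z_{v'}\in3Q_j\setminus(Q_1\cup\cdots\cup Q_{j-1})\,.
\end{equation*}
Cover~$3Q_j$ by~$C_0$ balls of radius~$r_j/2$. By the minimality of~$r_j$, each contains fewer than~$k$ centers outside~$Q_1\cup\cdots\cup Q_{j-1}$. If no such index~$j$ exists, then~$z_{v'}$ belongs to none of the~$Q_i$, and there are fewer than~$k$ possibilities for~$v'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.packing}]
Fix~$k\geq2$, and mark each approximating graph by the function of Lemma~\ref{l.packing} before choosing its root. The marks lie in a compact set, so a subsequence of the marked rooted graphs converges in law to a unimodular~$(G,\omega,o)$. It satisfies~$\E[\omega(o)^3]\leq1000/k$. The bound on the number of vertices which can be reached from~$o$ also passes to the limit, because its failure is an open condition.

For~$\lambda>0$, define~$\ell(xy)\coloneqq\lambda(\omega(x)+\omega(y))$. By~\eqref{e.mtp} and H\"older's inequality,
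\begin{equation*}
\E\sum_{e\ni o}\ell(e)^2\leq4\lambda^2\,\E\bigl[\deg(o)\omega(o)^2\bigr]\leq400\lambda^2k^{-2/3}\,\E\bigl[\deg(o)^3\bigr]^{1/3}\,.
\end{equation*}
Thus~$\ell$ is normalized for~$\lambda=ck^{1/3}$, with~$c>0$ independent of~$k$. On a path with at least one edge and~$\ell$-length at most~$\lambda/2$, the sum of~$\omega$ is less than one. Hence~$|B_\ell(o,\lambda/2)|\leq C_0k+1\leq C\lambda^3$ almost surely. Letting~$k\to\infty$ verifies the hypothesis of Theorem~\ref{t.conformal}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.finite}]
For an integer~$r\geq m$, let~$F_r$ be the set of rooted graphs for which~\eqref{e.finite} fails at the root for some positive function harmonic in~$B(o,r)$. These sets decrease with~$r$, and membership in~$F_r$ is determined by~$B(o,r+1)$.

If the corollary is false, there are finite tangency graphs~$G_n$ with degrees at most~$D$ and~$\P[(G_n,o_n)\in F_n]\geq\eps$. A subsequence converges to a limit of packings~$(G,o)$, which belongs to~$\bigcap_rF_r$ with probability at least~$\eps$. On this event, normalize the corresponding functions by~$h_r(o)=1$. By~\eqref{e.one.step}, a subsequence converges pointwise to a positive harmonic function~$h$ with~$\max_{B(o,m)}h\geq(1+\eps)\min_{B(o,m)}h$. This contradicts Theorem~\ref{t.packing}.
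\end{proof}

\section{Sharpness}
\label{s.sharpness}

Both examples of Theorem~\ref{t.sharpness} are built from the same trees. In the first, the sets of leaves are fibers of a product. In the second, they are subsets of~$\Z^4$ of dimension~$3/2$, arranged so that all the trees fit into~$\R^4$.

\subsection{Subdivided canopy trees}

Let~$q\geq2$. The canopy tree is the one-ended tree whose nodes have levels~$j=0,1,\ldots$, in which each node has one parent at the next level and each node of positive level has~$q$ children. The nodes of level zero are its leaves. Given positive integers~$L_j$, let~$\Tree$ be obtained by replacing every edge between levels~$j$ and~$j+1$ by a path with~$L_j$ edges, called a path of level~$j$.

If~$\sum_jq^{-j}L_j<\infty$, the subtree below a node of level~$j$ has between~$q^j$ and~$Cq^j$ vertices. These subtrees, with uniform roots, converge in law to~$\Tree$ with a random root, which is therefore unimodular.

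Let~$u$ be the function on~$\Tree$ which vanishes at the leaves and increases by~$q^j$ along each edge of a path of level~$j$, in the direction of the parent. At a node of level~$j+1$, the increment~$q^{j+1}$ above it balances the~$q$ increments~$q^j$ below it. Hence~$u$ is nonnegative and unbounded, and
\begin{equation}
u=0\mbox{ on the leaves}\,,\qquad\Delta u=\indc_{\{\text{leaves}\}}\mbox{ on }\Tree\,.
\label{e.tree.function}
\end{equation}

\subsection{The growth rate}

\begin{proof}[Proof of Theorem~\ref{t.sharpness}\ref{i.growth}]
We take~$q=2$ and make the paths as long as the transience of~$\Tree\times\Z$ allows. The example is a subgraph of~$\Tree\times\Tree\times\Z$.

\smallskip
\emph{Step 1.} The lengths. Choose integers~$j_1<j_2<\cdots$ so large that~$r_k\coloneqq2^{j_k}/(3k^3)$ satisfies~$r_k\geq k$ and~$\phi(r_k)\geq k^7$. Set
\begin{equation*}
a_j\coloneqq(j+1)^{-5/2}+\sum_{k\geq1}k^{-3}\indc_{\{j=j_k\}}\qquad\mbox{and}\qquad L_j\coloneqq\max_{i\leq j}\,\lceil2^ia_i\rceil\,.
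\end{equation*}
The sequence~$L_j$ is nondecreasing. Bounding the maximum by a sum gives
\begin{equation}
\sum_j(2^{-j}L_j)^{1/2}\leq C\sum_i(a_i+2^{-i})^{1/2}\leq C\,.
\label{e.summable}
\end{equation}

\smallskip
\emph{Step 2.} Transience of~$H\coloneqq\Tree\times\Z$. We use the standard resistance bound on the heat kernel, as in~\cite{BCK}. Let~$p_t$ be the kernel of~$e^{t\Delta}$ on~$\Tree$, and fix a leaf~$x$. There are~$2^j$ leaves within distance~$D_j\coloneqq2\sum_{i<j}L_i$ of~$x$, so one of them satisfies~$p_t(x,y)\leq2^{-j}$. The spectral theorem gives~$\Ener(p_t(x,\cdot))\leq p_t(x,x)/t$. By the Cauchy--Schwarz inequality along the path from~$x$ to~$y$,
\begin{equation*}
p_t(x,x)\leq2^{-j}+\bigl(D_j\,p_t(x,x)/t\bigr)^{1/2}\,.
\end{equation*}
Thus~$p_t(x,x)\leq3\cdot2^{-j}$ for~$t\geq t_j\coloneqq2^jD_j$. The heat kernel of~$H$ is the product of those of its factors, and that of~$\Z$ is at most~$Ct^{-1/2}$. The Green function of~$H$ is finite because, by~\eqref{e.summable},
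\begin{equation*}
\int_{t_1}^\infty p_t(x,x)\,t^{-1/2}\,dt\leq C\sum_{j\geq1}2^{-j}t_{j+1}^{1/2}\leq C\sum_{j\geq1}\sum_{i\leq j}2^{-(j-i)/2}(2^{-i}L_i)^{1/2}<\infty\,.
\end{equation*}

\smallskip
\emph{Step 3.} The graph and the harmonic function. Let~$G$ have vertex set~$\Tree\times H$. Join~$(x,z)$ to~$(x',z)$ if~$x\sim x'$, and join~$(x,z)$ to~$(x,z')$ if~$z\sim z'$ and~$x$ is a leaf. The graph is connected and has degrees at most six. With independent unimodular roots in the factors, it is unimodular, as one sees by applying~\eqref{e.mtp} in one factor at a time.

Fix~$z_0\in H$, let~$g_H$ be the Green function of~$H$, and define
\begin{equation*}
h(x,z)\coloneqq g_H(z_0,z)+u(x)\indc_{\{z=z_0\}}\,.
\end{equation*}
If~$x$ is not a leaf, then~$\Delta h(x,z)=0$ by~\eqref{e.tree.function}. If~$x$ is a leaf, the edge in the first factor contributes~$\indc_{\{z=z_0\}}$ to~$\Delta h(x,z)$, and the edges in the second contribute~$-\indc_{\{z=z_0\}}$. Thus~$h$ is harmonic, positive and unbounded.

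\smallskip
\emph{Step 4.} The volume. Let~$r\geq1$ and~$L_j>2r$. Distinct nodes of~$\Tree$ of level at least~$j$ are at distance greater than~$2r$, so a ball of radius~$r$ contains at most one of them. The ball is therefore covered by the subtree below one node of level~$j$ and three path segments of length at most~$2r$. Since~$L_j\leq C2^j$, it has at most~$C2^j$ vertices. Consequently,
\begin{equation*}
\sup_{v\in G}|B(v,r)|\leq Cr4^j\qquad\mbox{whenever }L_j>2r\,.
\end{equation*}
For~$r\geq2$ we may take~$2^j\leq Cr\log^{5/2}r$, which gives the bound~$Cr^3\log^5r$. For~$r=r_k$ we may take~$j=j_k$. The bound is then~$Ck^6r_k^3$, which is at most~$\phi(r_k)r_k^3$ for large~$k$.
\end{proof}

\subsection{Packings in four dimensions}

Call a map~$f$ from the vertices of a graph to~$\R^4$ \emph{regular} if~$|f(v)-f(v')|$ is bounded over all edges~$vv'$ and the number of vertices mapped into a unit cube is bounded over all unit cubes. The following lemma reduces the construction of a packing to that of a regular map.

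\begin{lemma}[From a regular map to a packing]
\label{l.regular}
If a connected graph has a regular map to~$\R^4$, then there is~$N$ such that inserting~$N$ new vertices in every edge produces the tangency graph of a packing in~$\R^4$.
\end{lemma}

\begin{proof}
After rounding, we may assume that~$f$ takes values in~$\Z^4$. Given a large constant~$C_1$, color the vertices with finitely many colors so that distinct vertices with~$|f(v)-f(v')|\leq C_1$ have different colors. Assign a vector in~$[0,1]^4$ to each color, with all the coordinates algebraically independent. Place each vertex~$v$ at~$f(v)$ plus the vector of its color, and draw the edges as straight segments.

Any set of at most four vertices with different colors is now affinely independent. If~$C_1$ is large enough, it follows that no edge contains a vertex other than its endpoints, that edges without a common endpoint are disjoint, and that edges with a common endpoint meet at a positive angle. Up to integer translations, only finitely many configurations of nearby edges occur. The corresponding distances and angles are therefore bounded below.

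Put a ball of a small fixed radius at each vertex. Fill the part of each edge between its two end balls with a row of~$N$ congruent tangent balls. For large~$N$, the balls of a row meet no balls other than their neighbors along that edge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.sharpness}\ref{i.four}]
We attach trees with~$q=8$ and~$L_j=4^j$ to~$\Z^4$ in a stationary way. We then construct the harmonic function and a regular map.

\smallskip
\emph{Step 1.} The graph. Let~$\xi_1,\xi_2$ be independent~$2$-adic integers with Haar distribution. A rectangle of level~$j$ is a set~$I_1\times I_2\subseteq\Z^2$, where~$I_1$ consists of~$4^j$ consecutive integers starting at a point congruent to~$\xi_1$ modulo~$4^j$, and~$I_2$ consists of~$2^j$ consecutive integers starting at a point congruent to~$\xi_2$ modulo~$2^j$. A rectangle of level~$j+1$ is the union of eight rectangles of level~$j$.

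Let~$b_i(x_2)\in\{0,1\}$ be the coefficient of~$2^i$ in the binary expansion of~$x_2-\xi_2$, and set~$\sigma_j(x_2)\coloneqq\sum_{i<j}4^ib_i(x_2)$. For a rectangle~$Q$ of level~$j$ and~$s,t\in\Z$, define the \emph{cell}
\begin{equation*}
Z(Q,s,t)\coloneqq\bigl\{\bigl(x_1,x_2,s+\sigma_j(x_2),t\bigr):(x_1,x_2)\in Q\bigr\}\,.
\end{equation*}
The cells of level~$j$ partition~$\Z^4$ into sets of~$8^j$ points. The digit~$b_j$ has a constant value~$b_j(Q)$ on~$Q$. A cell~$Z(Q',s,t)$ of level~$j+1$ is the union of the eight cells~$Z(Q,s+4^jb_j(Q),t)$ with~$Q\subseteq Q'$ of level~$j$, which we call its children.

Identify the cells of level zero with the sites of the nearest-neighbor lattice~$\Z^4$, and add a node for each cell of positive level. Join each cell of level~$j$ to its parent by a path with~$4^j$ edges. The resulting graph~$\Gamma$ has degrees at most nine. It is transient because it contains~$\Z^4$. The construction is stationary and ergodic under translations of~$\Z^4$.

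\smallskip
\emph{Step 2.} The harmonic function. A cell has at most~$Cr^{3/2}$ points in any Euclidean ball of radius~$r\geq1$. Indeed,~$\sigma_j$ is injective on~$I_2$, and its values have only the digits zero and one in base four. An interval of length~$2r$ contains at most~$Cr^{1/2}$ such numbers, and there are at most~$Cr$ choices of~$x_1$. The Green function of~$\Z^4$ is at most~$C(1+|x-y|)^{-2}$, so its sum over~$y$ in a cell is bounded by an absolute constant.

Let~$g$ be the Green function of~$\Gamma$. By Thomson's principle,~$\sum_{x,y\in Z}g(x,y)$ is the least energy of a flow on~$\Gamma$ with divergence~$\indc_Z$. Flows on~$\Z^4$ are flows on~$\Gamma$, and hence every cell~$Z$ satisfies
\begin{equation*}
\sum_{x,y\in Z}g(x,y)\leq C|Z|\,.
\end{equation*}
Let~$Z_j$ be the cell of level~$j$ containing the origin. By mass transport on~$\Z^4$,
\begin{equation*}
\E\sum_{y\in Z_j}g(0,y)=\E\Bigl[\frac1{|Z_j|}\sum_{x,y\in Z_j}g(x,y)\Bigr]\leq C\,.
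\end{equation*}
Set~$\Lambda\coloneqq\bigcup_jZ_j$. By monotone convergence,~$\sum_{y\in\Lambda}g(\cdot,y)$ is almost surely finite at the origin, and therefore everywhere by~\eqref{e.one.step}.

The added paths above~$\Lambda$ form a copy of~$\Tree$, which meets the rest of~$\Gamma$ only in its set of leaves~$\Lambda$. Extend the function~$u$ of~\eqref{e.tree.function} by zero outside this tree. Then~$\Delta u=\indc_\Lambda$ on~$\Gamma$, so
\begin{equation*}
h\coloneqq u+\sum_{y\in\Lambda}g(\cdot,y)
\end{equation*}
is harmonic, positive and unbounded.

\smallskip
\emph{Step 3.} A regular map. Send the node~$Z(Q,s,t)$ to~$(c_Q,s,t)$, where~$c_Q\in\R^2$ is the center of~$Q$. This is the identity on~$\Z^4$. We draw the path from a child of level~$j$ to its parent~$Z(Q',s,t)$ as two straight segments. Along the first,~$x_2$ and~$x_4$ are constant, while~$x_1$ moves to the first coordinate of~$c_{Q'}$ and~$x_3$ moves to~$s$. Along the second, only~$x_2$ changes. The first segment has extent~$4^j/2$ or~$3\cdot4^j/2$ in~$x_1$ and at most~$4^j$ in~$x_3$, and the second has length~$2^{j-1}$. The curve thus has length comparable to~$4^j$. Place the vertices of the path at equal distances along it. The images of neighbors are then at bounded distance.

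It remains to count the vertices in a unit cube. On the first segment,~$x_2$ is the midpoint of an interval~$I_2$ of level~$j$. On the second,~$x_1$ is the midpoint of an interval~$I_1$ of level~$j+1$. In each coordinate these midpoints belong to~$\frac12\Z$, and intervals of different levels have different midpoints. A unit cube therefore meets curves of only boundedly many levels.

At a fixed level, the projection of a curve to the~$(x_1,x_2)$-plane lies in the convex hull of~$Q'$, so only boundedly many pairs~$Q\subseteq Q'$ contribute. The curves for one such pair are the translates of a single curve by~$\{0\}^2\times\Z^2$. That curve has slope at most two over its projection, so its part above a unit square has bounded length and diameter. Only boundedly many of its translates meet the cube, each in boundedly many vertices. The map is therefore regular.

\smallskip
\emph{Step 4.} Finite packings. By Lemma~\ref{l.regular}, the graph~$\Gamma'$ obtained by inserting~$N$ vertices in every edge of~$\Gamma$ is a tangency graph in~$\R^4$. The constants in Step~3 are deterministic, so~$N$ may be taken deterministic. Extending~$h$ affinely along the subdivided edges gives a nonconstant positive harmonic function on~$\Gamma'$.

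Extend the map of Step~3 affinely as well, and let~$G_n$ be the subgraph of~$\Gamma'$ induced by the vertices mapped into~$[-n,n)^4$. It is the tangency graph of a finite packing. The map is regular and commutes with translations. By the ergodic theorem,~$G_n$ with a uniform root therefore converges in law to~$\Gamma'$, biased by the number of vertices mapped into~$[0,1)^4$ and rooted uniformly at one of them. This is the required limit of packings.
\end{proof}

\end{document}
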